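\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\spk}{\mathfrak{sp}(k)}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Elliptic Genera of HyperK\"ahler Manifolds]
{Elliptic Genera of HyperK\"ahler Manifolds.\\
Bounds on Chern Numbers and Symplectic Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Chern numbers of a compact irreducible hyperK\"ahler manifold of complex
dimension $2k$ are shown to be at most $(k+1)(12k)^{4k}$ in absolute value.
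Hence only finitely many elliptic genera and complex cobordism classes occur in
each dimension. We also bound the order of every finite group of symplectic
automorphisms in terms of $k$, and prove that $\int c_2^{\,k}>0$. The proofs
express the Todd form as a Gaussian average of non-negative volume forms.
\end{abstract}

\maketitle

\section{Introduction}

The Euler number of a K3 surface is fixed by Noether's formula,
\begin{equation*}
  2=\chi(\mathcal{O})=\frac{1}{12}\int c_2 .
\end{equation*}
This one number determines the elliptic genus~\cite{EOTY},
\begin{equation*}
  Z_{K3}(z;\tau)=8\sum_{a=2,3,4}
  \left(\frac{\theta_a(z;\tau)}{\theta_a(0;\tau)}\right)^2 ,
\end{equation*}
and with it the multiplicities $90,462,1540,\dots$ of the massive
representations of the $\mathcal{N}=4$ superconformal algebra. Eguchi and
Hikami~\cite{EH1} expressed these multiplicities as a Rademacher series, and
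they were soon related to the Mathieu group $M_{24}$~\cite{EOT}. The symmetries
of the surface are also severely restricted: a finite group of symplectic
automorphisms has order at most $960$~\cite{Nikulin,Mukai}.

Eguchi and Hikami went on to hyperK\"ahler manifolds of complex dimension $2k$,
for which they found the entropy~\cite{EH1,EH2}
\begin{equation}\label{entropy}
  S=2\pi\sqrt{\frac{k^2}{k+1}\,n}.
\end{equation}
Here the elliptic genus is a weak Jacobi form of index $k$. The relation
$\chi(\mathcal{O})=k+1$ fixes only one of its coefficients, and modularity
leaves the other parameters free. To limit the possible spectra one has to bound
the Chern numbers.

Such a bound would follow from the conjectured finiteness of the number of
deformation types (see Refs.~\cite{Huy03,Sawon}). For $k=2$ it follows from
Guan's bounds on the Betti numbers~\cite{Guan}. In arbitrary dimension, Hitchin
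and Sawon~\cite{HS} proved $\int\td^{1/2}>0$, and Jiang~\cite{Jiang} proved that
the Riemann--Roch polynomial has positive coefficients. Both used
Rozansky--Witten theory. Finiteness is known for manifolds with a Lagrangian
fibration, and hence for $b_2\geq5$ granted the SYZ conjecture~\cite{EFGMS}. A
linear bound on $b_2$ has recently been given in Ref.~\cite{FWZ}. The route
through fibrations needs an isotropic class in $H^2$, which need not exist when
$b_2\leq4$. We know of no earlier bound on the Chern numbers, or on the Euler
number alone, that covers all hyperK\"ahler manifolds of a dimension $2k\geq6$.

In this paper we prove that every Chern number of every compact irreducible
hyperK\"ahler manifold of dimension $2k$ is bounded in absolute value by
\begin{equation}\label{Bk}
  B_k=(k+1)\,(12k)^{4k}.
\end{equation}
This is Theorem~\ref{thm:bound}. It comes from a pointwise statement: the Todd
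form is non-negative and dominates all Chern forms of the same degree. The same
method gives new inequalities among Chern numbers (Theorem~\ref{thm:pos}). One
of them is $\int c_2^{\,k}>0$, a case of the question of Oberdieck, Song and
Voisin~\cite{OSV} on the positivity of monomial Chern numbers.

We also apply the method to the fixed loci of automorphisms. This gives a
boundedness theorem of Nikulin--Mukai type in every dimension, together with the
finiteness of the set of twined elliptic genera (Theorem~\ref{thm:aut}).

Several ingredients are borrowed. The algebra of $SU(2)$-invariant two-forms is
standard in Verbitsky's work~\cite{Verb}. The Todd class as a product over the
Fourier modes of a loop, and as an expectation value, goes back to Atiyah and
Witten~\cite{Atiyah} and to Bismut~\cite{Bismut}. Controlling all Chern numbers
by a single positive one is familiar for nef vector bundles~\cite{DPS}. What is
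new here is that on a hyperK\"ahler manifold the quantity being averaged has a
sign, and that this can be turned into an upper bound.

The paper is arranged as follows. Section~\ref{sec:curv} collects facts about
the curvature. Section~\ref{sec:genus} recalls the elliptic genus and the fixed
point formula. In section~\ref{sec:gauss} we prove the pointwise estimate,
deduce the results on Chern numbers, and compare them with known examples.
Automorphisms are treated in section~\ref{sec:aut}, and we end with some
remarks.

\section{HyperK\"ahler Curvature and Invariant Two-Forms}\label{sec:curv}

Throughout, $X$ is a compact irreducible hyperK\"ahler manifold of complex
dimension $2k$. That is, $X$ is a simply connected compact K\"ahler manifold,
and $H^{2,0}(X)$ is spanned by a symplectic form $\sigma$. We use the following
facts~\cite{Beauville}. The algebra $H^*(X,\mathcal{O})$ has basis
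$1,\bar\sigma,\dots,\bar\sigma^k$, so that
\begin{equation}\label{todd}
  \int_X\td(X)=k+1 .
\end{equation}
Each K\"ahler class contains a unique Ricci-flat K\"ahler form $\omega$. Its
metric has holonomy $Sp(k)$, with parallel complex structures $I$, $J$, $K$.

At a point we identify $(TX,I)$ with $\mathbb{C}^{2k}$, on which $J$ is
anti-unitary. The Lie algebra $\spk$ consists of the skew-Hermitian matrices
commuting with $J$. An element $\xi$ has eigenvalues
$\pm\I\xi_1,\dots,\pm\I\xi_k$ with $\xi_a\geq0$, and we put
\begin{equation*}
  \langle\xi,\eta\rangle=-\tfrac12\Tr(\xi\eta),
  \qquad
  \|\xi\|=\xi_1+\dots+\xi_k .
\end{equation*}
The latter is half the trace norm, so it satisfies the triangle inequality. For
$v\in\mathbb{C}^{2k}$ define
\begin{equation*}
  \Phi(v)=\I\left(v\,v^*-(Jv)(Jv)^*\right)\in\spk .
\end{equation*}
This is a real quadratic map, and
\begin{equation}\label{moment}
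  \|\Phi(v)\|=|v|^2,
  \qquad
  v^*\eta\,v=\I\,\langle\Phi(v),\eta\rangle
  \quad\text{for }\eta\in\spk .
\end{equation}

Let $\Theta$ be the curvature of the Levi-Civita connection divided by $2\pi$.
It is a two-form with values in $\spk$, and the total Chern form is
\begin{equation*}
  \det(1+\I\Theta)=\prod_{a=1}^k(1-x_a^2),
\end{equation*}
where $\pm x_a$ are the Chern roots. Each $\xi\in\spk$ gives a real two-form on
the tangent space,
\begin{equation*}
  F_\xi=\langle\xi,\Theta\rangle .
\end{equation*}
The curvature endomorphisms commute with $I$, $J$, $K$. By the symmetry
$R_{abcd}=R_{cdab}$, the two-form $F_\xi$ is therefore invariant under $I$, $J$
and $K$. The even powers of such a form have a definite sign.

\begin{lemma}\label{lem:sign}
Let $F$ be a real two-form, invariant under $I$, $J$, $K$, on a quaternionic
Hermitian space of complex dimension $2m$. There are real numbers
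$f_1,\dots,f_m$ such that, for $0\leq j\leq m$,
\begin{equation*}
  (-1)^j\,\frac{F^{2j}}{(2j)!}\wedge\frac{\omega^{2m-2j}}{(2m-2j)!}
  =e_j(f_1^2,\dots,f_m^2)\,\vol ,
\end{equation*}
where $e_j$ is the elementary symmetric polynomial and
$\vol=\omega^{2m}/(2m)!$.
\end{lemma}

\begin{proof}
The skew endomorphism associated with $F$ lies in $\mathfrak{sp}(m)$, so it can
be diagonalized by $Sp(m)$. We may thus write $\omega=\sum_{a=1}^{2m}\omega_a$,
where $\omega_a$ are the area forms of orthogonal complex lines, and
$F=\sum_{a=1}^m f_a(\omega_{2a-1}-\omega_{2a})$. The top degree part of
$\exp(\omega+tF)$ is $\prod_a(1-t^2f_a^2)\vol$. Compare coefficients of
$t^{2j}$.
\end{proof}

\section{Elliptic Genus and Fixed Point Formula}\label{sec:genus}

\subsection{Twined Elliptic Genus}

Let $g$ be an automorphism of $X$ of finite order which preserves $\sigma$. We
allow $g=1$. For a virtual bundle $V$ obtained from $T=TX$ by tensor operations,
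set
\begin{equation*}
  L(g,V)=\sum_i(-1)^i\Tr\left(g\mid H^i(X,V)\right).
\end{equation*}
With $q=\E^{2\pi\I\tau}$ and $y=\E^{2\pi\I z}$, the twined elliptic genus is
\begin{equation*}
  Z_{X,g}(z;\tau)=y^{-k}\,L\Bigl(g,\ \bigotimes_{n\geq1}
  \Lambda_{-yq^{n-1}}T^*\otimes\Lambda_{-y^{-1}q^{n}}T\otimes
  S_{q^n}T^*\otimes S_{q^n}T\Bigr).
\end{equation*}
For $g=1$ this is the elliptic genus $Z_X$. By the Riemann--Roch theorem it
depends only on the Chern numbers of $X$.

\subsection{Contribution of a Fixed Component}

Choose a $g$-invariant K\"ahler class. By uniqueness of the Ricci-flat metric,
$g$ is an isometry preserving $I$, $J$, $K$. A component $Y$ of the fixed locus
is then a totally geodesic hyperK\"ahler submanifold, of complex dimension $2m$
say. When $g=1$ we have $Y=X$ and $m=k$.

Along $Y$ the tangent bundle splits into parallel eigenbundles,
\begin{equation*}
  TX|_Y=\bigoplus_{0\leq\alpha<2\pi}E_\alpha,
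  \qquad g|_{E_\alpha}=\E^{\I\alpha},\qquad E_0=TY .
\end{equation*}
The restriction of $\Theta$ to $Y$ takes values in the centralizer
$\mathfrak{k}$ of $g$ in $\spk$. We write $\Theta_\alpha$ for its block on
$E_\alpha$. By a \emph{Chern number of $Y$} we mean the integral over $Y$ of a
monomial in the Chern classes of the bundles $E_\alpha$. It is an integer.

The form $\sigma$ pairs the eigenvalue $\E^{\I\alpha}$ and Chern root $x$ with
$\E^{-\I\alpha}$ and $-x$. We have
\begin{equation*}
  \left(1-\E^{-\I\alpha-x}\right)\left(1-\E^{\I\alpha+x}\right)
  =4\sin^2\frac{\alpha-\I x}{2}.
\end{equation*}
The holomorphic Lefschetz formula~\cite{AS} therefore reads
\begin{equation}\label{lefschetz}
  L(g,V)=\sum_Y D_Y\int_Y\ch_g(V)\,\mathcal{T},
\end{equation}
where $\ch_g$ is the equivariant Chern character and
\begin{equation*}
  D_Y=\prod_{\alpha\neq0}\Bigl(2\sin\frac{\alpha}{2}\Bigr)^{-\rk E_\alpha},
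  \qquad
  \mathcal{T}=\td(Y)\prod_{\alpha\neq0}\ \prod_{x\text{ root of }E_\alpha}
  \frac{\sin\frac{\alpha}{2}}{\sin\frac{\alpha-\I x}{2}} .
\end{equation*}
We regard $\mathcal{T}$ as a Chern--Weil form, and denote by $\mathcal{T}_{2j}$
its component of real degree $4j$. For $g=1$ it is the Todd form of $X$.

Since the roots of $TY$ come in opposite pairs, $\td(Y)$ is the product of
$(x/2)/\sinh(x/2)$ over all of them. The product formula for the sine now gives,
in each degree,
\begin{equation}\label{product}
  \mathcal{T}=\lim_{N\to\infty}\prod_{(\alpha,n)}
  \det\Bigl(1+\frac{\Theta_\alpha}{\alpha+2\pi n}\Bigr)^{-1}.
\end{equation}
Here and below, $(\alpha,n)$ runs over the angles that occur and the integers
$|n|\leq N$, with $(0,0)$ omitted.

\section{Gaussian Averages and Chern Numbers}\label{sec:gauss}

\subsection{The Todd Form as a Gaussian Average}

Fix a point of $Y$ and an integer $1\leq j\leq m$. For $\xi\in\mathfrak{k}$
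restrict $F_\xi$ to $TY$, and define $p_j(\xi)$ by
\begin{equation}\label{pj}
  p_j(\xi)\,\vol
  =(-1)^j\,\frac{F_\xi^{2j}}{(2j)!}\wedge\frac{\omega^{2m-2j}}{(2m-2j)!}.
\end{equation}
Thus $p_j$ is a homogeneous polynomial of degree $2j$ on $\mathfrak{k}$. By
Lemma~\ref{lem:sign} it is non-negative.

Let $v_{\alpha,n}$ be independent Gaussian vectors in the fibres of $E_\alpha$,
with density proportional to $\E^{-|v|^2}$. Since $v_{\alpha,n}$ is an
eigenvector of $g$, the element $\Phi(v_{\alpha,n})$ lies in $\mathfrak{k}$.
Put
\begin{equation*}
  \Xi_N(v)=\sum_{(\alpha,n)}\frac{\Phi(v_{\alpha,n})}{\alpha+2\pi n}
  \in\mathfrak{k}.
\end{equation*}
For a skew-Hermitian matrix $A$ the Gaussian integral gives
$\Ex\exp(-v^*Av)=\det(1+A)^{-1}$. With~\eqref{moment} we obtain, for
$\eta\in\mathfrak{k}$,
\begin{equation*}
  \prod_{(\alpha,n)}\det\Bigl(1+\frac{\eta_\alpha}{\alpha+2\pi n}\Bigr)^{-1}
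  =\Ex\exp\bigl(-\I\langle\Xi_N,\eta\rangle\bigr).
\end{equation*}
The parts of degree $2j$ are polynomials in $\eta$, so we may substitute
$\eta=\Theta$. Then~\eqref{product} and~\eqref{pj} give
\begin{equation}\label{average}
  \mathcal{T}_{2j}\wedge\frac{\omega^{2m-2j}}{(2m-2j)!}=t_j\,\vol,
  \qquad
  t_j=\lim_{N\to\infty}\Ex\,p_j(\Xi_N)\geq0 .
\end{equation}

The next lemma says that the single average $t_j$ controls the whole polynomial
$p_j$.

\begin{lemma}\label{lem:key}
For every $\xi\in\mathfrak{k}$,
\begin{equation}\label{key}
  0\leq p_j(\xi)\leq\frac{(4\pi k\,\|\xi\|)^{2j}}{(2j)!}\;t_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi\neq0$ and $N\geq k$. The operators $g$ and $\xi$ commute with each
other and with $J$. Hence there is an orthonormal basis
$b_1,Jb_1,\dots,b_k,Jb_k$ of common eigenvectors with $\xi b_a=\I\xi_ab_a$ and
$\xi_a\geq0$. Then $\xi=\sum_a\xi_a\Phi(b_a)$.

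Say $b_a\in E_{\alpha_a}$. Put $n_a=a$ if $\alpha_a=0$, and $n_a=a-1$ otherwise.
The pairs $(\alpha_a,n_a)$ are distinct, and
$0<\alpha_a+2\pi n_a\leq2\pi k$. Let $w=(w_{\alpha,n})$ have components
\begin{equation*}
  w_{\alpha_a,n_a}=\sqrt{(\alpha_a+2\pi n_a)\,\xi_a}\;b_a ,
\end{equation*}
all others being zero. By construction
\begin{equation*}
  \Xi_N(w)=\xi,\qquad |w|^2\leq2\pi k\,\|\xi\| .
\end{equation*}

We split the Gaussian vector $v=(v_{\alpha,n})$ along the real line through $w$,
\begin{equation*}
  v=\frac{s}{\sqrt2\,|w|}\,w+v' .
\end{equation*}
Here $s$ is a standard real normal variable, independent of $v'$. For fixed
$v'$, the function $s\mapsto p_j(\Xi_N(v))$ is a non-negative polynomial of
degree at most $4j$. The map $\Xi_N$ is quadratic and $p_j$ is homogeneous, so
the coefficient of $s^{4j}$ equals $p_j(\xi)/(2|w|^2)^{2j}$, whatever $v'$ is.
By Lemma~\ref{lem:hermite} of the Appendix, the mean over $s$ is at least
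$(2j)!$ times this coefficient. Averaging over $v'$, we get
\begin{equation*}
  \Ex\,p_j(\Xi_N)\geq\frac{(2j)!\;p_j(\xi)}{(4\pi k\,\|\xi\|)^{2j}} .
\end{equation*}
It remains to let $N\to\infty$.
\end{proof}

\subsection{Domination of the Chern Forms}

We pass from powers of one two-form to arbitrary products. Let
$\eta_1,\dots,\eta_{2j}\in\mathfrak{k}$ have norm at most $1$. Two-forms
commute, so the polarization identity gives
\begin{equation*}
  (-1)^jF_{\eta_1}\wedge\dots\wedge F_{\eta_{2j}}\wedge
  \frac{\omega^{2m-2j}}{(2m-2j)!}
  =\frac{1}{2^{2j}}\sum_{\epsilon_i=\pm1}\epsilon_1\cdots\epsilon_{2j}\;
  p_j\Bigl(\sum_i\epsilon_i\eta_i\Bigr)\vol .
\end{equation*}
Each argument of $p_j$ has norm at most $2j$. By~\eqref{key} and
$(2j)^{2j}/(2j)!\leq\E^{2j}$, the coefficient of $\vol$ has absolute value at
most
\begin{equation}\label{mixed}
  (4\pi\E k)^{2j}\,t_j .
\end{equation}

Take an orthonormal basis of $E_\alpha$. By~\eqref{moment}, a diagonal entry of
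$\Theta_\alpha$ is $b^*\Theta b=\I F_{\Phi(b)}$, and an off-diagonal entry is
\begin{equation*}
  b^*\Theta\,b'=\frac{\I}{4}\sum_{\nu=0}^3\I^{-\nu}F_{\Phi(b+\I^\nu b')},
  \qquad \|\Phi(b+\I^\nu b')\|=2 .
\end{equation*}
So every entry is a combination of forms $F_\eta$ with $\eta\in\mathfrak{k}$ and
$\|\eta\|=1$, whose coefficients have total modulus at most $2$. For a product
of $2j$ entries the bound~\eqref{mixed} is therefore multiplied by at most
$2^{2j}$.

The Chern form $c_i(E_\alpha)$ is a sum of principal minors of
$\I\Theta_\alpha$. It thus consists of at most $(2k)^i$ products of $i$ entries,
with coefficients of modulus one. A monomial of real degree $4j$ in the Chern
forms consists of at most $(2k)^{2j}$ products of $2j$ entries. The total
constant is $(16\pi\E k^2)^{2j}$, and $16\pi\E<144$. We have proved the
following.

\begin{proposition}\label{prop:dom}
Let $c$ be a monomial of real degree $4j$ in the Chern forms of the bundles
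$E_\alpha$. Then at every point of $Y$,
\begin{equation*}
  \left|c\wedge\omega^{2m-2j}\right|
  \leq(12k)^{4j}\;\mathcal{T}_{2j}\wedge\omega^{2m-2j}.
\end{equation*}
\end{proposition}

Now take $g=1$ and $j=m=k$, and integrate over $X$. By~\eqref{todd} the right
hand side becomes the number $B_k$ of~\eqref{Bk}. Chern numbers are integers,
and they determine both the complex cobordism class and the elliptic genus. We
arrive at our main result.

\begin{theorem}\label{thm:bound}
Let $X$ be a compact irreducible hyperK\"ahler manifold of complex dimension
$2k$. Every Chern number of $X$ satisfies
\begin{equation*}
  \left|\int_Xc_{i_1}\cdots c_{i_r}\right|\leq(k+1)\,(12k)^{4k}.
\end{equation*}
For each $k$, such manifolds realize only finitely many Euler numbers, elliptic
genera and complex cobordism classes.
\end{theorem}

If the odd Betti numbers of $X$ vanish, the Euler number is the total Betti
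number. In that case all Betti numbers are at most $B_k$.

The $\mathcal{N}=4$ multiplicities are read off from $Z_X$. So at each level $k$
only finitely many spectra come from hyperK\"ahler manifolds. In particular the
large $n$ asymptotics behind~\eqref{entropy} hold uniformly in $X$.

\subsection{Inequalities for Chern Numbers}

We keep $g=1$. For a partition $\mu$ with at most $k$ parts, let $s_\mu$ be the
Schur polynomial, and put
\begin{equation*}
  S_\mu=s_\mu(-x_1^2,\dots,-x_k^2),\qquad
  N_\mu=\prod_{a=1}^k\frac{(2\mu_a+2k-2a+1)!}{(2k-2a+1)!}.
\end{equation*}
The classes $S_\mu$ are polynomials in $c_2,c_4,\dots$. For instance
$S_{(1^j)}=c_{2j}$, while $(-1)^jS_{(j)}$ is the Segre class of real degree
$4j$.

Suppose that $\xi$ is a random element of $\spk$ with an $Sp(k)$-invariant law
having finite moments. By~\eqref{pj}, the component of real degree $4j$ of the
characteristic form $\Ex\exp(\I\langle\xi,\Theta\rangle)$, multiplied by
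$\omega^{2k-2j}/(2k-2j)!$, equals $\Ex\,p_j(\xi)\vol$. It is therefore
non-negative. We make two choices.

First let $\xi$ be uniformly distributed on an adjoint orbit. The characteristic
form is then $\sum_\mu s_\mu(\xi_1^2,\dots,\xi_k^2)\,S_\mu/N_\mu$,
by~\eqref{HC} in the Appendix.

Next let $\xi$ be a standard Gaussian for $\langle\ ,\ \rangle$. The
characteristic form is $\exp(-\frac12\sum_ax_a^2)=\exp(c_2/2)$. In this case the
integral is strictly positive, for the following reason. By~\eqref{todd}
and~\eqref{average}, there is a point of $X$ at which $p_k(\xi)>0$ for some
$\xi$. For this $\xi$ all the numbers $f_a$ of Lemma~\ref{lem:sign} are
non-zero, so $p_j(\xi)>0$ for every $j$. The Gaussian mean of $p_j$ is then
positive at this point, and so is $t_j$ by Lemma~\ref{lem:key}.

Since any K\"ahler class could be used, we obtain the following.

\begin{theorem}\label{thm:pos}
Let $\omega$ be a K\"ahler class on $X$, and let $1\leq j\leq k$. Then
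\begin{equation}\label{strict}
  \int_Xc_2^{\,j}\,\omega^{2k-2j}>0,\qquad
  \int_X\td_{2j}\,\omega^{2k-2j}>0 .
\end{equation}
Moreover, for all real $y_1,\dots,y_k\geq0$,
\begin{equation}\label{schur}
  \sum_{|\mu|=j}\frac{s_\mu(y_1,\dots,y_k)}{N_\mu}
  \int_XS_\mu\,\omega^{2k-2j}\geq0 .
\end{equation}
\end{theorem}

The second inequality in~\eqref{strict} is Jiang's theorem~\cite{Jiang}, which
here receives a pointwise proof.

\subsection{Numerical Checks}

The constant $B_k$ is crude, and in low dimensions~\eqref{schur} gives much
better bounds. In this subsection we omit the integral signs, and write
$e(X)=c_{2k}$ for the Euler number.

For $k=2$ we have $N_{(2)}=840$ and $N_{(1,1)}=120$. The choices
$(y_1,y_2)=(1,0)$ and $(1,1)$ give
\begin{equation*}
  c_2^2-c_4\geq0,\qquad 3c_2^2+4c_4\geq0 .
\end{equation*}
Equation~\eqref{todd} reads $3c_2^2-c_4=2160$, so $-432\leq e(X)\leq1080$. This
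is consistent with the sharper results of Guan. The two known types have
$e(X)=324$ and $108$.

For $k=3$ we have $N_{(3)}=332640$, $N_{(2,1)}=60480$ and $N_{(1,1,1)}=5040$.
The choices $(1,0,0)$, $(1,1,0)$ and $(1,1,1)$ show that
\begin{align*}
  u_1&=c_2^3-2c_2c_4+c_6,\\
  u_2&=4c_2^3+3c_2c_4-7c_6,\\
  u_3&=5c_2^3+12c_2c_4+16c_6
\end{align*}
are non-negative. Equation~\eqref{todd} reads $10c_2^3-9c_2c_4+2c_6=241920$,
and we find
\begin{equation*}
  69u_1+9u_2+u_3=2661120,\qquad 3u_1-2u_2+u_3=33\,e(X).
\end{equation*}
Hence every irreducible hyperK\"ahler sixfold satisfies
\begin{equation*}
  -17920\leq e(X)\leq80640 .
\end{equation*}
The Chern numbers of the three known types~\cite{EGL,NW,MRS} give the following
values.
\begin{equation*}
  \begin{array}{l||rrr|rrr}
    X & c_2^3 & c_2c_4 & c_6 & u_1 & u_2 & u_3\\
    \hline\hline
    K3^{[3]} & 36800 & 14720 & 3200 & 10560 & 168960 & 411840\\
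    \mathrm{Kum}_3 & 30208 & 6784 & 448 & 17088 & 138048 & 239616\\
    \mathrm{OG}6 & 30720 & 7680 & 1920 & 17280 & 132480 & 276480
  \end{array}
\end{equation*}
In each case the three inequalities hold.

\section{Symplectic Automorphisms}\label{sec:aut}

We return to a symplectic automorphism $g\neq1$ of finite order. It acts
trivially on $H^*(X,\mathcal{O})$, so~\eqref{lefschetz} gives
\begin{equation}\label{sumrule}
  \sum_YD_Y\,T_Y=k+1,\qquad T_Y=\int_Y\mathcal{T}.
\end{equation}
By~\eqref{average} every term is non-negative. (For an isolated fixed point,
$T_Y=1$.) There is thus no cancellation between components.

Call $Y$ \emph{essential} if one of its Chern numbers is non-zero. An isolated
point is essential. The other components contribute nothing to
any $L(g,V)$.

Proposition~\ref{prop:dom} bounds each Chern number of $Y$ by $(12k)^{4m}T_Y$.
Chern numbers are integers, so an essential component satisfies
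\begin{equation}\label{lower}
  T_Y\geq(12k)^{-4m}.
\end{equation}
We also have $D_Y\geq2^{-(2k-2m)}$, and $2^{2k-2m}(12k)^{4m}\leq(12k)^{4k}$.
It follows from~\eqref{sumrule} that there are at most $B_k$ essential
components, and that their Chern numbers are at most $B_k$ in absolute value.

Next we bound the rotation angles. Suppose that $g$ has an eigenvalue of order
$d>1$ along an essential component $Y$. Replace $g$ by a power $g^a$, with $a$
prime to the order of $g$, so that this eigenvalue becomes $\E^{2\pi\I/d}$. The
fixed locus is unchanged and the eigenbundles are only relabelled, so $Y$ is
still essential. The eigenvalue and its partner under $\sigma$ give
\begin{equation*}
  D_Y\geq\Bigl(2\sin\frac{\pi}{d}\Bigr)^{-2}2^{-(2k-2m-2)}
  \geq\frac{d^2}{\pi^2}\;2^{-(2k-2m)} .
\end{equation*}
Applying~\eqref{sumrule} and~\eqref{lower} to $g^a$, we get
\begin{equation}\label{order}
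  d\leq\pi\sqrt{B_k}.
\end{equation}
The number of essential components, their eigenvalues and their Chern numbers
thus range over a finite set depending only on $k$. By~\eqref{lefschetz}, these
data determine $Z_{X,g}$.

Finally let $G$ be a finite group of symplectic automorphisms. We construct a
virtual character of $G$ supported at the identity. Let $\mathcal{U}$ be the set
of non-zero numbers of the form
\begin{equation*}
  \sum_{a=1}^k\left(2-\zeta_a-\zeta_a^{-1}\right),
\end{equation*}
where the $\zeta_a$ are roots of unity of order at most $\pi\sqrt{B_k}$. This is
a finite Galois-stable set of algebraic integers. Therefore
\begin{equation*}
  f(u)=\prod_{s\in\mathcal{U}}(u-s)^{2k}
\end{equation*}
has integer coefficients, and $f(0)\neq0$. Consider the $G$-equivariant virtual
bundles
\begin{equation*}
  U=2k-TX,\qquad
  W=f(0)^{k+1}-\bigl(f(0)-f(U)\bigr)^{k+1}.
\end{equation*}

The Chern character $\ch(U)$ begins with $c_2$, so $\ch(U^{k+1})=0$ for
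dimensional reasons. Since $f(0)-f(u)$ is divisible by $u$, we obtain
\begin{equation*}
  L(1,W)=(k+1)\,f(0)^{k+1}.
\end{equation*}
Now let $g\neq1$, and let $Y$ be an essential component of its fixed locus. Then
$m<k$, and the constant term $2k-\Tr g$ of $\ch_g(U)$ is positive.
By~\eqref{order} it belongs to $\mathcal{U}$. The remaining part of $\ch_g(U)$
has vanishing $2k$-th power on $Y$, so $\ch_g(f(U))=0$. As a polynomial in $U$,
the bundle $W$ is divisible by $f(U)$. Hence $L(g,W)=0$.

The function $g\mapsto L(g,W)$ is a virtual character of $G$. Its inner product
with the trivial character is $(k+1)f(0)^{k+1}/|G|$, and this must be an
integer. Setting $M_k=(k+1)|f(0)|^{k+1}$, we conclude as follows.

\begin{theorem}\label{thm:aut}
For each $k$ there is a positive integer $M_k$ with the following property. If
a finite group $G$ acts faithfully by symplectic automorphisms on a compact
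irreducible hyperK\"ahler manifold $X$ of dimension $2k$, then $|G|$ divides
$M_k$. Moreover, as $X$ and $g$ vary, only finitely many twined elliptic genera
$Z_{X,g}$ occur.
\end{theorem}

The automorphisms acting trivially on $H^2(X)$ form a finite
group~\cite{Huy99}. Its order is therefore bounded in terms of the dimension
alone.

\section{Concluding Remarks}

On a K3 surface the equation $\chi(\mathcal{O})=2$ determines the elliptic
genus. We have seen that in every dimension the equation
$\chi(\mathcal{O})=k+1$ determines it up to finitely many possibilities, and
that it bounds the finite symplectic symmetry groups as well. Neither result
uses a condition on $b_2$ or a fibration.

Our constants are far from the values in known examples. Some of the loss is
inherent in the method. The assignment $\int S_\mu=0$ for $\mu\neq(1^k)$ and
$e(X)=\frac12(k+1)(2k+2)!$ is compatible with~\eqref{todd} and with the case
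$j=k$ of~\eqref{schur}. It gives the upper bounds $1080$ and $80640$ found
above. A bound of smaller order would need further input.

We have not bounded the individual Betti numbers when odd cohomology is present,
because an index does not see cancellations between even and odd degrees. The
finiteness of deformation types in full generality, and the positivity of all
monomial Chern numbers, are also not settled here.

\appendix
\section{Two Classical Formulae}

\begin{lemma}\label{lem:hermite}
Let $Q(s)=as^{2n}+\cdots$ be a real polynomial of degree at most $2n$ which is
non-negative on $\mathbb{R}$. If $s$ is a standard normal variable, then
$\Ex\,Q(s)\geq n!\,a$.
\end{lemma}

\begin{proof}
We may assume $a>0$. Write $Q=|R|^2$, where $R$ is a complex polynomial of
degree $n$ with leading coefficient $\sqrt a$. Expand $R$ in the monic Hermite
polynomials. These are orthogonal, and the one of degree $n$ has mean square
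$n!$.
\end{proof}

Let $\xi,\eta\in\spk$ have eigenvalues $\pm\I\xi_a$ and $\pm\I\eta_a$.
Harish-Chandra's formula~\cite{HC} states that
\begin{equation*}
  \int_{Sp(k)}\E^{\I\langle h\xi h^{-1},\eta\rangle}\,\mathrm{d}h
  =\mathrm{const}\cdot
  \frac{\det\left(\sin\xi_a\eta_b\right)_{a,b}}
  {\prod_a\xi_a\eta_a\;\prod_{a<b}(\xi_a^2-\xi_b^2)(\eta_a^2-\eta_b^2)},
\end{equation*}
where $\mathrm{d}h$ is the Haar probability measure. Expand the sine and apply
the Cauchy--Binet formula. The constant is fixed by the value $1$ at $\eta=0$,
and the result is
\begin{equation}\label{HC}
  \int_{Sp(k)}\E^{\I\langle h\xi h^{-1},\eta\rangle}\,\mathrm{d}h
  =\sum_\mu\frac{s_\mu(\xi_1^2,\dots,\xi_k^2)\;
  s_\mu(-\eta_1^2,\dots,-\eta_k^2)}{N_\mu}.
\end{equation}
When $\eta=\Theta$, the $\eta_a^2$ are replaced by the $x_a^2$.

\begin{thebibliography}{99}

\bibitem{Atiyah} M.~F.~Atiyah, \emph{Circular symmetry and stationary-phase
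approximation}, Ast\'erisque \textbf{131} (1985), 43--59.

\bibitem{AS} M.~F.~Atiyah and I.~M.~Singer, \emph{The index of elliptic
operators III}, Ann. of Math. \textbf{87} (1968), 546--604.

\bibitem{Beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la
premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983),
755--782.

\bibitem{Bismut} J.-M.~Bismut, \emph{The Atiyah--Singer theorems: a
probabilistic approach I, II}, J. Funct. Anal. \textbf{57} (1984), 56--99,
329--348.

\bibitem{DPS} J.-P.~Demailly, T.~Peternell and M.~Schneider, \emph{Compact
complex manifolds with numerically effective tangent bundles}, J. Algebraic
Geom. \textbf{3} (1994), 295--345.

\bibitem{EH1} T.~Eguchi and K.~Hikami, \emph{Superconformal algebras and mock
theta functions 2. Rademacher expansion for K3 surface}, Commun. Number Theory
Phys. \textbf{3} (2009), 531--554.

\bibitem{EH2} T.~Eguchi and K.~Hikami, \emph{$\mathcal{N}=4$ superconformal
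algebra and the entropy of hyperK\"ahler manifolds}, JHEP \textbf{02} (2010),
019.

\bibitem{EOT} T.~Eguchi, H.~Ooguri and Y.~Tachikawa, \emph{Notes on the K3
surface and the Mathieu group $M_{24}$}, Exp. Math. \textbf{20} (2011), 91--96.

\bibitem{EOTY} T.~Eguchi, H.~Ooguri, A.~Taormina and S.-K.~Yang,
\emph{Superconformal algebras and string compactification on manifolds with
$SU(n)$ holonomy}, Nucl. Phys. B \textbf{315} (1989), 193--221.

\bibitem{EGL} G.~Ellingsrud, L.~G\"ottsche and M.~Lehn, \emph{On the cobordism
class of the Hilbert scheme of a surface}, J. Algebraic Geom. \textbf{10}
(2001), 81--100.

\bibitem{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri and R.~Svaldi,
\emph{Boundedness of some fibered K-trivial varieties}, preprint (2025).

\bibitem{FWZ} J.~Fu, S.~Wang and Z.~Zheng, \emph{A linear bound for the second
Betti number of hyperk\"ahler manifolds}, arXiv:2611.39840.

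\bibitem{Guan} D.~Guan, \emph{On the Betti numbers of irreducible compact
hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. \textbf{8}
(2001), 663--669.

\bibitem{HC} Harish-Chandra, \emph{Differential operators on a semisimple Lie
algebra}, Amer. J. Math. \textbf{79} (1957), 87--120.

\bibitem{HS} N.~Hitchin and J.~Sawon, \emph{Curvature and characteristic numbers
of hyper-K\"ahler manifolds}, Duke Math. J. \textbf{106} (2001), 599--615.

\bibitem{Huy99} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic
results}, Invent. Math. \textbf{135} (1999), 63--113.

\bibitem{Huy03} D.~Huybrechts, \emph{Finiteness results for compact
hyperk\"ahler manifolds}, J. Reine Angew. Math. \textbf{558} (2003), 15--22.

\bibitem{Jiang} C.~Jiang, \emph{Positivity of Riemann--Roch polynomials and Todd
classes of hyperk\"ahler manifolds}, J. Algebraic Geom. \textbf{32} (2023),
239--269.

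\bibitem{MRS} G.~Mongardi, A.~Rapagnetta and G.~Sacc\`a, \emph{The Hodge diamond
of O'Grady's six-dimensional example}, Compos. Math. \textbf{154} (2018),
984--1013.

\bibitem{Mukai} S.~Mukai, \emph{Finite groups of automorphisms of K3 surfaces
and the Mathieu group}, Invent. Math. \textbf{94} (1988), 183--221.

\bibitem{NW} M.~Nieper-Wi{\ss}kirchen, \emph{On the Chern numbers of generalised
Kummer varieties}, Math. Res. Lett. \textbf{9} (2002), 597--606.

\bibitem{Nikulin} V.~V.~Nikulin, \emph{Finite automorphism groups of K\"ahler K3
surfaces}, Trans. Moscow Math. Soc. \textbf{38} (1980), 71--135.

\bibitem{OSV} G.~Oberdieck, J.~Song and C.~Voisin, \emph{Hilbert schemes of K3
surfaces, generalized Kummer, and cobordism classes of hyper-K\"ahler
manifolds}, Pure Appl. Math. Q. \textbf{18} (2022), 1723--1748.

\bibitem{Sawon} J.~Sawon, \emph{Topological bounds on hyperk\"ahler manifolds},
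preprint (2021).

\bibitem{Verb} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler
manifold}, J. Algebraic Geom. \textbf{5} (1996), 633--669.

\end{thebibliography}

\end{document}
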